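\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{problem}{Problem}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\epsilon{\varepsilon}
\def\kappa{\varkappa}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Undecidability of Analytic Hypoellipticity]{Analytic Hypoellipticity for Sums of Squares Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Since the Treves conjecture was disproved, it has been an open problem to find another stratification, or some other computable condition, that characterizes the analytic hypoelliptic sums of squares. We show that there is no such condition.

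To each Diophantine equation we attach a sum of squares of polynomial vector fields, satisfying H\"ormander's condition, which is analytic hypoelliptic exactly when the equation has no integer solution. We also construct a family $P_\lambda$ which is analytic hypoelliptic for almost every real $\lambda$ and for no rational $\lambda$. All these operators are elliptic outside a line and have one Poisson--Treves stratum, which is symplectic.
\end{abstract}
\maketitle

\section{Introduction}

Let $X_1,\dots,X_N$ be real vector fields with real analytic coefficients in an open subset $\Omega$ of a Euclidean space, and let
\begin{equation}\label{eq:sos}
P=-\sum_{j=1}^N X_j^2 .
\end{equation}
We always assume that
\begin{itemize}
\item[(H)] the fields and their iterated brackets span the tangent space at each point of $\Omega$.
\end{itemize}
By H\"ormander's theorem of 1967, \cite{H67}, $P$ is then $C^\infty$ hypoelliptic. It is called \emph{analytic hypoelliptic} in $\Omega$ if a distribution $u$ is real analytic in every open subset of $\Omega$ in which $Pu$ is.

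Condition (H) does not give this property, as Baouendi and Goulaouic, \cite{BG}, and Ole\u\i nik and Radkevi\v c, \cite{OR}, found in the early seventies. On the positive side, Gru\v sin, \cite{Gr}, treated a class of quasi-homogeneous operators. Treves, \cite{T78}, and Tartakoff, \cite{Ta}, obtained analytic hypoellipticity when the characteristic set is a symplectic manifold on which the symbol vanishes exactly to second order.

In 1996 Treves, \cite{T99}, proposed a general answer; see also \cite{BT}. He divided $\Char(P)$ into analytic manifolds, on each of which two numbers are constant: the rank of the symplectic form, and the length of the shortest nonvanishing Poisson bracket of the symbols of the fields. He conjectured that $P$ is analytic hypoelliptic precisely when all these strata are symplectic. The results of Christ in two variables, \cite{C96}, and of Cordaro and Hanges in codimension two, \cite{CH}, supported this.

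In 2016 Albano, Bove and Mughetti, \cite{ABM}, disproved the conjecture. For $1<r<p<q$ the operator
\begin{equation}\label{eq:abm}
D_1^2+D_2^2+x_1^{2(r-1)}(D_3^2+D_4^2)+x_2^{2(p-1)}D_3^2+x_2^{2(q-1)}D_4^2
\end{equation}
has one stratum, which is symplectic, and it has non analytic null solutions. Bove and Mughetti then gave a counterexample whose characteristic manifold has codimension two, \cite{BM2}. We refer to \cite{BMs} for a survey, and to \cite{BM26} for recent work in two variables. These examples rule out one particular stratification, and they leave the main question open.

\begin{problem}
Correct the Treves conjecture: find a stratification, or any other condition that can be computed from the vector fields, which is equivalent to the analytic hypoellipticity of \eqref{eq:sos}.
\end{problem}

We prove that this problem has no solution. No algorithm decides whether a sum of squares with coefficients in $\Z[x]$, satisfying (H), is analytic hypoelliptic. Moreover, along a line in the space of coefficients, the property and its negation can both hold on dense sets. The obstruction is already present among operators with a single symplectic stratum. Our examples need many variables, and they do not exclude criteria of a non effective nature, for instance in terms of a distance in phase space as in \cite{C98}.

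\medskip
The method comes from \cite{ABM}. There the oscillator in $x_1$ is replaced by one of its eigenvalues. An imaginary frequency, small compared with the real one, is then adjusted until an eigenvalue of the remaining semiclassical operator cancels that constant. The eigenfunction lives in two wells which approach the characteristic manifold without lying on it, so that the stratification does not detect them. We replace the two wells by a shrinking copy of an arbitrary real algebraic set, carrying arbitrary polynomial vector fields. A small imaginary frequency can cancel the energy of the oscillators if a certain integral along a closed trajectory of these fields is not zero. The existence of such a trajectory can encode a Diophantine equation.

Several other known ideas are used. Complex dilations go back to Aguilar and Combes, \cite{AC}, and our sufficient condition is in the spirit of \cite{Gr} and of the deformation argument of Sj\"ostrand, \cite{Sj83}. The a priori estimate drawn from analytic hypoellipticity is that of \cite{OR}. The effect of an imaginary vector potential along a loop is familiar from the model of Hatano and Nelson, \cite{HN}. The function $Q^2+\sum\sin^2\pi\lambda_l$ of Section 5 is the device used by Richardson, \cite{Ri}, to bring Diophantine equations into analysis. Undecidability is known for the existence of power series solutions of partial differential equations, \cite{DL}, and small divisors are known to govern \emph{global} hypoellipticity on tori in the absence of (H), \cite{GW}. We know of no earlier result of either kind for the local regularity of operators satisfying (H).

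The paper is organized as follows. Section 2 contains the statements and the construction on which they rest, Theorem \ref{th:3}. In Section 3 we prove the part of that theorem which denies analytic hypoellipticity, and in Section 4 the part which asserts it. The arithmetic applications are in Section 5. Two estimates needed in Section 3 are proved in Appendices A and B.

\section{Statement of the Result}

We write $D=-i\partial$ and $\jp{q}=(1+|q|^2)^{1/2}$. All our operators act in $\R^n_x\times\R_t$ and have the form
\begin{equation}\label{eq:P}
P=\sum_{i=1}^n\big(D_i-A_i(x)D_t\big)^2+W(x)D_t^2,\qquad W=\sum_\nu h_\nu^2 ,
\end{equation}
where the $A_i$ and the $h_\nu$ are real polynomials and
\begin{equation}\label{eq:AW}
A_i(0)=0,\qquad W^{-1}(0)=\{0\}.
\end{equation}
We regard $A=\sum A_i\,dx_i$ as a $1$-form. Condition (H) holds, because the fields $(\partial^\alpha h_\nu)\partial_t$ are brackets of the given ones. The characteristic set
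$$
\Char(P)=\{(x,t;\xi,\tau)\ |\ x=\xi=0,\ \tau\ne0\}
$$
is symplectic, and every Poisson bracket restricts on it to a constant multiple of $\tau$. Thus it is a single Poisson--Treves stratum, up to the sign of $\tau$.

\begin{theorem}\label{th:1}
There is an algorithm which, given $Q\in\Z[\lambda_1,\dots,\lambda_m]$, produces an operator $P_Q$ of the form \eqref{eq:P}, \eqref{eq:AW} in $\R^{6m+13}$, with $A_i,h_\nu\in\Z[x]$, such that:
\begin{itemize}
\item[i)] if $Q$ has a zero in $\Z^m$, then $P_Q$ is not analytic hypoelliptic in any neighborhood of the origin;
\item[ii)] if $Q$ has no zero in $\Z^m$, then $P_Q$ is analytic hypoelliptic in the whole space.
\end{itemize}
\end{theorem}

\begin{theorem}\label{th:2}
There are operators $P_\lambda$, $\lambda\in\R$, of the form \eqref{eq:P}, \eqref{eq:AW} in $\R^{15}$, in which one vector field is an affine function of $\lambda$ and the others are fixed, such that:
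\begin{itemize}
\item[i)] if $\lambda$ is rational, then $P_\lambda$ is not analytic hypoelliptic in any neighborhood of the origin;
\item[ii)] if $\lambda$ is irrational and not a Liouville number, then $P_\lambda$ is analytic hypoelliptic in the whole space.
\end{itemize}
\end{theorem}

By the theorem of Davis, Putnam, Robinson and Matiyasevich, \cite{Ma}, no algorithm decides whether an integer polynomial has an integer zero. This remains true for polynomials in $11$ variables, \cite{Sun}. Recall also that a subanalytic subset of $\R$ is a locally finite union of points and intervals. We obtain the answer to the Problem.

\begin{corollary}\label{cor:1}
No algorithm decides whether a sum of squares of vector fields in $\R^{79}$, with integer polynomial coefficients and satisfying {\rm(H)}, is analytic hypoelliptic near the origin. In a polynomial family of sums of squares satisfying {\rm(H)}, the parameters giving analytic hypoelliptic operators need not form a subanalytic set.
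\end{corollary}

Both theorems come from one construction. Its data are finitely many real polynomial vector fields $Y_j=Y_j(q)\cdot\partial_q$ in $\R^d$, an equal number of real polynomials $f_j$, and a polynomial map $g$ from $\R^d$ to a Euclidean space. Fix an integer $K\ge1$ with $K\ge3\deg f_j$ for all $j$. Set $\zeta(\mu)=\mu/(1+\mu^2)$ and
\begin{multline}\label{eq:calW}
\mathcal W(q,p,\mu,\epsilon)=(1+\mu^2)^2\Big\{\sum_j\big(Y_j(q)\cdot p-\zeta(\mu)f_j(q)\big)^2\\
+|g(q)|^2+\epsilon^2\big(p\cdot p+\jp{q}^{4K}\big)\Big\}.
\end{multline}
This is a sum of squares of polynomials in $(q,p,\mu,\epsilon)\in\R^{2d+2}$. Fix an integer $a$ which is at least twice the degree of each of them.

Let $n=6+2d$ and $x=(z,x',x'')$, where $x',x''\in\R^d$ and $z=(z_1,z_2,z_3)\in(\R^2)^3$. Let $(r_j,\phi_j)$ be the polar coordinates of $z_j$, and define
\begin{equation}\label{eq:var}
\rho=|z|^2,\quad q=\frac{x'}{\rho^2},\quad p=\frac{x''}{\rho^2},\quad
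\mu=\frac{r_2^2}{\rho^2}-1,\quad \epsilon=\frac{r_3^2}{\rho}+\rho ,
\end{equation}
\begin{equation}\label{eq:def}
\begin{split}
A&=\rho^a\Big(\sum_{j=1}^3r_j^2\,d\phi_j+x''\cdot dx'\Big),\\
W&=|x|^{4a+12}+\rho^{2a+4}\,\mathcal W(q,p,\mu,\epsilon).
\end{split}
\end{equation}
The form $A$ has polynomial coefficients. Since $\rho^2q$, $\rho^2p$, $\rho^2\mu$ and $\rho^2\epsilon$ belong to $\Z[x]$, the choice of $a$ makes $W$ an explicit sum of squares of polynomials. These have integer coefficients if the data have, and \eqref{eq:AW} holds.

\begin{theorem}\label{th:3}
Let $P$ be the operator in $\R^{2d+7}$ defined by \eqref{eq:P} and \eqref{eq:def}.
\begin{itemize}
\item[i)] Suppose that there are a closed Lipschitz curve $\gamma\colon[0,1]\to g^{-1}(0)$ and real functions $c_j\in L^\infty(0,1)$ with
\begin{equation}\label{eq:loop}
\dot\gamma=\sum_jc_jY_j(\gamma),\qquad \int_0^1\sum_jc_j(s)f_j(\gamma(s))\,ds\neq0 .
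\end{equation}
Then $P$ is not analytic hypoelliptic in any neighborhood of the origin.
\item[ii)] Suppose that there is a real function $\chi\in C^2(\R^d)$ with
\begin{equation}\label{eq:chi}
|Y_j\chi-f_j|\le C|g|,\qquad |\chi|+\jp{q}\big(|\nabla\chi|+|\nabla^2\chi|\big)\le C
\end{equation}
in $\R^d$, for all $j$. Then $P$ is analytic hypoelliptic in the whole space.
\end{itemize}
\end{theorem}

\begin{remark}
The stratum of our operators has dimension two. The 2016 preprint of \cite{ABM} mentions, without proof, that the Treves conjecture holds for a single symplectic stratum of that dimension. Part {\rm i)} shows that this requires further hypotheses.
\end{remark}

\section{Proof of Theorem \ref{th:3}}

In this section we prove part i). We assume \eqref{eq:loop} and that $P$ is analytic hypoelliptic near the origin, and we derive a contradiction.

We use the two constants theorem in the following form. Let $\Psi$ be holomorphic for $|\nu|\le\varrho$, with values in a Banach space. If $\|\Psi\|\le M_1$ in the disc and $\|\Psi\|\le M_0\le M_1$ on its real diameter, then
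\begin{equation}\label{eq:two}
\|\Psi(\nu)\|\le M_0\,(M_1/M_0)^{C|\im\nu|/\varrho},\qquad|\nu|\le\varrho/2,
\end{equation}
with an absolute constant $C$.

\medskip\noindent
\textbf{Complex frequencies.}
On functions $e^{i\tau t}v(x)$ the operator $P$ acts as
$$
L_\tau=\sum_i(D_i-\tau A_i)^2+\tau^2W .
$$
Put $\kappa=a+1$ and, for small $\theta\in\C$,
$$
\delta_\theta(z,x',x'')=(e^{\theta/2}z,\ e^{2\theta}x',\ e^{-\theta}x'').
$$
Then $\delta_\theta^*A=e^{\kappa\theta}A$. Composition with $\delta_\theta$ turns $\rho,q,p,\mu,\epsilon$ into
$$
e^\theta\rho,\quad q,\quad e^{-3\theta}p,\quad \mu_\theta=e^{-\theta}(\mu+1)-1,\quad \epsilon_\theta=\frac{r_3^2}{\rho}+e^\theta\rho .
$$
Uniformly in $x$ we have
\begin{equation}\label{eq:slow}
1+\mu_\theta^2=(1+O(\theta))(1+\mu^2),\qquad \epsilon_\theta=(1+O(\theta))\epsilon .
\end{equation}
Let $A_z$ be the $z$ component of $A$, let $W_\theta=e^{-2\kappa\theta}W\circ\delta_\theta$, and set
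$$
L_{\tau,\theta}=e^{-\theta}(D_z-\tau A_z)^2+e^{-4\theta}(D_{x'}-\tau\rho^ax'')^2+e^{2\theta}D_{x''}^2+\tau^2W_\theta .
$$
For holomorphic $v$ the chain rule gives
\begin{equation}\label{eq:conj}
L_{\tau,\theta}(v\circ\delta_\theta)=(L_{\tau'}v)\circ\delta_\theta,\qquad \tau'=\tau e^{-\kappa\theta}.
\end{equation}
Analytic hypoellipticity enters only through the next lemma, which is proved in Appendix A.

\begin{lemma}\label{lem:decay}
Let $B\subset\R^n$ be a ball centered at $0$. There are a concentric ball $B'\subset B$ and constants $\theta_1,c,C>0$ such that, for $\tau\ge1$ and $|\theta|\le\theta_1$, every solution $u\in L^2(B)$ of $L_{\tau,\theta}u=0$ satisfies
$$
\|u\|_{L^2(B')}\le Ce^{-c\tau}\|u\|_{L^2(B)} .
$$
\end{lemma}

\noindent
\textbf{Separation of the oscillators.}
Fix three real parameters
\begin{equation}\label{eq:par}
\beta\ge1,\qquad|\mu_0|\le\tfrac12,\qquad0<\epsilon_0<1 .
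\end{equation}
For a large integer $k$ define
$$
\rho_*=(\beta/k)^{1/3},\qquad\tau=\beta\rho_*^{-a-4},
$$
$$
k_2=\lfloor(1+\mu_0)\beta\rho_*^{-2}\rfloor,\qquad k_3=\lfloor\epsilon_0k\rfloor,\qquad k_1=k-k_2-k_3 ,
$$
and define $r_{*j}>0$ by $\tau\rho_*^ar_{*j}^2=k_j$. Then $|r_*|^2=\rho_*$, and as $k\to\infty$
$$
\frac{r_{*2}^2}{\rho_*^2}\to1+\mu_0,\qquad \frac{r_*}{\sqrt{\rho_*}}\to\mathbf e=(\sqrt{1-\epsilon_0},\,0,\,\sqrt{\epsilon_0}).
$$

The operator $L_{\tau,\theta}$ commutes with the rotations of each $z_j$. We restrict its Dirichlet form to the subspace $\mathcal H_k\subset H^1_0(B)$ of the functions $e^{i\sum k_j\phi_j}w(r,x',x'')$, and we rescale:
$$
r=r_*+\rho_*^2y,\qquad x'=\rho_*^2\tilde q,\qquad x''=\rho_*^2\tilde p .
$$
The rescaled domains eventually contain any given compact subset of $\R^{3+2d}$. Up to a constant factor, Lebesgue measure becomes $dm_k=\prod_j(r_j/r_{*j})\,dy\,d\tilde q\,d\tilde p$. We write $\|w\|$ for the norm of $L^2(dm_k)$. With the notation
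\begin{equation}\label{eq:Lambda}
R=\frac\rho{\rho_*},\qquad \Lambda_j=\frac{R^ar_j^2-r_{*j}^2}{\rho_*^2\,r_j},
\end{equation}
the quadratic form of $\rho_*^4L_{\tau,\theta}$ on $\mathcal H_k$ is
\begin{multline*}
\mathfrak l_{k,\theta}(w)=\int\Big\{e^{-\theta}|D_yw|^2+e^{-4\theta}|(D_{\tilde q}-\beta R^a\tilde p)w|^2+e^{2\theta}|D_{\tilde p}w|^2\\
+\beta^2\big(e^{-\theta}|\Lambda|^2+\rho_*^{-2a-4}W_\theta\big)|w|^2\Big\}\,dm_k .
\end{multline*}
Let $W^0$ be obtained from $W$ by replacing every $f_j$ with $0$. We set $V_k=|\Lambda|^2+\rho_*^{-2a-4}W^0$ and compare $\mathfrak l_{k,\theta}$ with the positive form
$$
\mathfrak n_k(w)=\int\Big\{|D_yw|^2+|(D_{\tilde q}-\beta R^a\tilde p)w|^2+|D_{\tilde p}w|^2+\beta^2V_k|w|^2\Big\}\,dm_k .
$$
The following lemma is proved in Appendix B.

\begin{lemma}\label{lem:garding}
There are a ball $B$ centered at $0$ and a number $\theta_0>0$, both depending only on $P$, such that the following holds for every choice of the parameters \eqref{eq:par}.
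\begin{itemize}
\item[a)] There is $C$ such that, for large $k$, $|\theta|\le\theta_0$ and $w\in\mathcal H_k$,
$$
|\mathfrak l_{k,\theta}(w)-\mathfrak n_k(w)|\le\tfrac12\mathfrak n_k(w)+C\|w\|^2 .
$$
\item[b)] For every $T$ there is a compact subset of $\R^{3+2d}$ which contains $\{V_k\le T\}$ for all large $k$.
\end{itemize}
\end{lemma}

We fix this ball and take $\theta_1\le\theta_0$ as in Lemma \ref{lem:decay}. It is essential that $\theta_1$ does not depend on the parameters \eqref{eq:par}.

Let $k\to\infty$. Locally uniformly in $(y,\tilde q,\tilde p)$, the density of $dm_k$ tends to $1$ and $R=1+2\rho_*r_*\cdot y+O(\rho_*^3)$. Consequently
$$
\Lambda\to2\big(y+a(\mathbf e\cdot y)\mathbf e\big),\qquad (q,p,\mu,\epsilon_\theta)\to(\tilde q,\tilde p,\mu_0,\epsilon_0),
$$
and $\rho_*^{-2a-4}|x|^{4a+12}\to0$. In the limit we drop the tildes. The variable $y$ then appears only in the harmonic oscillator
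$$
H=D_y^2+4\beta^2|y+a(\mathbf e\cdot y)\mathbf e|^2,
$$
whose lowest eigenvalue is $E=2(a+3)\beta$. The limit operator is
$$
L_\infty(\theta)=e^{-\theta}(H-E)+M\big(\theta,\ e^{-\theta}(1+\mu_0)-1\big),
$$
where $M$ is the following operator in $\R^{2d}$:
\begin{multline}\label{eq:M}
M(\theta,\mu)=e^{-\theta}E+e^{-4\theta}(D_q-\beta p)^2+e^{2\theta}D_p^2\\
+\beta^2e^{2\theta}\,\mathcal W(q,e^{-3\theta}p,\mu,\epsilon_0).
\end{multline}
Let $\mathcal V$ be the Hilbert space of those $w$ for which
$$
(D_q-\beta p)w,\quad D_pw,\quad\Big(|p|+\jp q^{2K}+|g|+\sum_j|Y_j\cdot p|\Big)w
$$
are in $L^2(\R^{2d})$. It is compactly embedded in $L^2$, and truncation and mollification show that $C_0^\infty$ is dense in it. Since $f_j=o(\jp q^{2K})$ at infinity, $M(\theta,\mu)+C$ is coercive on $\mathcal V$ for large $C$, provided $\theta$ and $\arg(1+\mu^2)$ are smaller than an absolute constant. Thus $M(\theta,\mu)\colon\mathcal V\to\mathcal V^*$ is a holomorphic family of Fredholm operators of index $0$. Decreasing $\theta_1$ if necessary, the same is true of $L_\infty(\theta)$, $|\theta|\le\theta_1$, on the space defined by the additional conditions $D_yw,\ |y|w\in L^2$.

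\begin{proposition}\label{prop:model}
For all parameters \eqref{eq:par} and all $|\theta|<\theta_1$, the operator $M(\theta,e^{-\theta}(1+\mu_0)-1)$ is invertible.
\end{proposition}

\begin{proof}
Let $L_k(\theta)\colon\mathcal H_k\to\mathcal H_k^*$ be the operator of the form $\mathfrak l_{k,\theta}$. It is Fredholm of index $0$. We first show that it is invertible for large $k$ and $|\theta|\le\theta_1$. Let $w$ be in its kernel, with $\|w\|=1$. By rotation invariance $w$ defines a solution of $L_{\tau,\theta}u=0$ in $B$. Lemma \ref{lem:garding} bounds $\int V_k|w|^2dm_k$, and so half of the mass of $w$ lies in a fixed compact set. In the original variables this set is contained in $B'$ when $k$ is large. Since $\tau\to\infty$, this contradicts Lemma \ref{lem:decay}.

Next we record a compactness property. Suppose that $L_k(\theta_k)w_k=\psi_k$ along a sequence $k\to\infty$, where $\theta_k\to\theta$, the norms $\|w_k\|$ are bounded, and $\|\psi_k-\psi\|\to0$ for some $\psi\in C_0^\infty$. By Lemma \ref{lem:garding} a), $\mathfrak n_k(w_k)$ is bounded. A subsequence therefore converges, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, to a function $w$. By lower semicontinuity $w$ is in the form domain of $L_\infty$, and testing against $C_0^\infty$ gives $L_\infty(\theta)w=\psi$. By Lemma \ref{lem:garding} b) no mass is lost, so that $\|w\|_{L^2}=\lim\|w_k\|$ along the subsequence.

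The operator $L_\infty(0)$ is positive, hence invertible. By the analytic Fredholm theorem, any given $\theta_*$ with $|\theta_*|<\theta_1$ is the center of a small circle on which $L_\infty(\theta)$ is invertible. On this circle the $L^2$ operator norms of $L_k(\theta)^{-1}$ are bounded uniformly for large $k$. Otherwise the compactness property, with $\|w_k\|=1$ and $\psi=0$, would produce a nonzero null vector of some $L_\infty(\theta)$ on the circle. By the maximum principle the same bound holds at $\theta_*$.

Now apply the compactness property to $w_k=L_k(\theta_*)^{-1}\psi$. It shows that the range of $L_\infty(\theta_*)$ contains $C_0^\infty$. Being Fredholm of index $0$, $L_\infty(\theta_*)$ is invertible. A null vector of $M$, multiplied by the ground state of $H$, would be a null vector of $L_\infty(\theta_*)$. Hence $M$ is injective, and therefore invertible.
\end{proof}

\noindent
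\textbf{Removal of the dilation.}
From now on $\epsilon_0=\beta^{-1/2}$ and $\beta$ is large. Constants are independent of $\beta$ unless they carry it as a subscript.

\begin{lemma}\label{lem:imag}
If $\beta$ is large, $M(0,i\sigma)$ is invertible for $0\le\sigma\le\beta^{-1/4}$.
\end{lemma}

\begin{proof}
Consider $N(\nu,\mu)=M(\nu-\log(1+\mu),\mu)$ for complex $|\nu|,|\mu|\le\varrho$, where $\varrho>0$ is small and independent of $\beta$. If $\nu$ is real, $N(\nu,\mu)$ is invertible by Proposition \ref{prop:model}, applied with $1+\mu_0=e^\nu$. It is also invertible for all $|\nu|\le\varrho$ if $|\mu|\le\varrho_\beta=c\beta^{-1/2}$ with $c$ small. Indeed $|\mu f_j|$ is then bounded by a small multiple of $\epsilon_0\jp q^{2K}$, so that the form of \eqref{eq:M} is coercive.

Expand $N(\nu,\mu)^{-1}=\sum_lN_l(\nu)\mu^l$. The $N_l$ are holomorphic for $|\nu|\le\varrho$. Cauchy's inequalities give $\|N_l(\nu)\|\le C_\beta\varrho_\beta^{-l}$ in that disc, and $\|N_l(\nu)\|\le C_\beta\varrho^{-l}$ for real $\nu$. By \eqref{eq:two},
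$$
\|N_l(\nu)\|\le C_\beta\varrho^{-l}(\varrho/\varrho_\beta)^{Cl|\im\nu|/\varrho}\le C_\beta(2/\varrho)^l
$$
if $|\nu|\le2\beta^{-1/4}$ and $\beta$ is large. For these $\nu$ the series converges when $|\mu|<\varrho/2$, and by analytic continuation its sum is the inverse of $N(\nu,\mu)$. Take $\mu=i\sigma$ and $\nu=\log(1+i\sigma)$.
\end{proof}

\noindent
\textbf{The lowest eigenvalue.}
It remains to show that the lowest eigenvalue of $M(0,i\sigma)$ reaches zero before $\sigma$ reaches $\beta^{-1/4}$. The polynomial $\mathcal W$ is quadratic in $p$. We take a Fourier transform in $p$, normalized so that $\beta p$ becomes $D_\eta$ and $D_p^2$ becomes $\beta^2|\eta|^2$. With $b=1-\sigma^2$, this turns $M(0,i\sigma)$ into the elliptic operator with real coefficients
$$
\widehat M_\sigma=-\sum_i(Z_i+\omega_i)^2+U,
$$
$$
U=E+\beta^2|\eta|^2+\beta^2b^2|g(q)|^2+\beta b^2\jp q^{4K}.
$$
Here the pairs $(Z_i,\omega_i)$ run through
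\begin{equation}\label{eq:Z}
(\partial_{q_l}-\partial_{\eta_l},\,0),\qquad(b\beta^{-1/2}\partial_{\eta_l},\,0),\qquad\big(bY_j(q)\cdot\partial_\eta,\ \beta\sigma f_j(q)\big).
\end{equation}
The fields $Z_i$ are divergence free. The form domain consists of the $w$ with $Z_iw,\ U^{1/2}w\in L^2$, and it contains the negative part of each of its real elements.

Choose $C_\beta>0$ so that $\widehat M_\sigma+C_\beta$ is coercive for $0\le\sigma\le\beta^{-1/4}$. The operator $T_\sigma=C_\beta(\widehat M_\sigma+C_\beta)^{-1}$ is compact on $L^2$ and norm continuous in $\sigma$, so its spectral radius is continuous in $\sigma$. It preserves positivity, as one sees by testing the equation against the negative part of the solution. Hence its spectral radius belongs to its spectrum (\cite{Sch}, Proposition V.4.1). The radius is less than $1$ at $\sigma=0$, where $\widehat M_0\ge E$ is self-adjoint. It never equals $1$, by Lemma \ref{lem:imag}. It is therefore less than $1$ at $\sigma=\beta^{-1/4}$, and we fix this value of $\sigma$.

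Let $\psi_0>0$ be a Gaussian and $\varphi=\sum_{l\ge1}T_\sigma^l\psi_0\ge0$. Then $\widehat M_\sigma\varphi=C_\beta\psi_0>0$, and $\varphi$ is smooth. At a zero of $\varphi$ we would have $\widehat M_\sigma\varphi\le0$, so $\varphi=e^\Phi$ with $\Phi$ smooth. In terms of $\Theta_i=Z_i\Phi+\omega_i$, the inequality $\widehat M_\sigma\varphi\ge0$ reads
$$
\sum_i\big(Z_i\Theta_i+\Theta_i^2\big)\le U .
$$
Multiplying by $\psi^2$, with $\psi\in C_0^\infty$ real, and integrating by parts, we get
\begin{equation}\label{eq:log}
\int\psi^2|\Theta|^2\le2\int U\psi^2+4\sum_i\int|Z_i\psi|^2 .
\end{equation}
Let $\psi_s$ be a fixed bump function, rescaled to the ball of radius $\beta^{-1/2}$ centered at $(\gamma(s),0)$ and normalized in $L^2$. On that ball $U\le C\beta$, because $g(\gamma(s))=0$. So \eqref{eq:log} gives $\int\psi_s^2|\Theta|\le C\beta^{1/2}$. On the same ball, by \eqref{eq:Z},
\begin{align*}
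Y_j(\gamma(s))\cdot\nabla_q\Phi
&=Y_j(\gamma(s))\cdot(\nabla_q-\nabla_\eta)\Phi\\
&\quad+\big(Y_j(\gamma(s))-Y_j(q)\big)\cdot\nabla_\eta\Phi+Y_j(q)\cdot\nabla_\eta\Phi\\
&=-b^{-1}\beta\sigma f_j(\gamma(s))+O\big(|\Theta|+\beta^{1/2}\big).
\end{align*}
The function $s\mapsto\int\psi_s^2\Phi$ is Lipschitz, has the same value at $0$ and at $1$, and has derivative $\int\psi_s^2\,\dot\gamma(s)\cdot\nabla_q\Phi$. Integrating this derivative we find
$$
\beta^{3/4}\int_0^1\sum_jc_j(s)f_j(\gamma(s))\,ds=O(\beta^{1/2}).
$$
For large $\beta$ this contradicts \eqref{eq:loop}. Part i) is proved.

\section{Proof of Theorem \ref{th:3} (Cont'd)}

We now prove part ii). We begin with a criterion valid for the whole class \eqref{eq:P}. It asks that a complex change of the frequency can be compensated by a deformation of $x$ and a change of gauge. These need only be Lipschitz in $x$.

\begin{proposition}\label{prop:ah}
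Let $P$ be given by \eqref{eq:P}, \eqref{eq:AW}, let $B$ be a ball centered at $0$, and let $\kappa>0$. Suppose that $F_\theta\colon B\to\C^n$ and $G_\theta\colon B\to\C$ depend holomorphically on $\theta$ near $0$, with values in the Lipschitz maps, vanish at $x=0$, and are real for real $\theta$. Suppose also that $F_0(x)=x$, $G_0=0$, and that, almost everywhere in $B$ and uniformly in $\theta$,
\begin{equation}\label{eq:S}
|W\circ F_\theta|\le CW,\qquad\big|e^{-\kappa\theta}F_\theta^*A-A-dG_\theta\big|\le CW^{1/2}.
\end{equation}
Then $P$ is analytic hypoelliptic in $\R^{n+1}$.
\end{proposition}

\begin{proof}
Multiply $F_\theta(x)-x$ and $G_\theta$ by a real function in $C_0^\infty(B)$ equal to $1$ near $0$. This preserves \eqref{eq:S}, since $W$ has a positive lower bound away from $0$. For small real $\theta$, $F_\theta$ is now a bi-Lipschitz map of $B$ onto itself. Put
$$
\widetilde A_\theta=e^{-\kappa\theta}F_\theta^*A-dG_\theta,\qquad\widetilde W_\theta=e^{-2\kappa\theta}W\circ F_\theta,
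$$
and let $J_\theta=\det F_\theta'$, $\Gamma_\theta=({}^tF_\theta'F_\theta')^{-1}$. From \eqref{eq:AW} and \eqref{eq:S} we have $|dG_\theta|\le C|x|$. The Schwarz lemma then gives
\begin{equation}\label{eq:schwarz}
\begin{gathered}
|F_\theta'-I|\le C|\theta|,\qquad|G_\theta|\le C|\theta||x|^2,\\
|\widetilde A_\theta-A|\le C|\theta|W^{1/2},\qquad|\widetilde W_\theta-W|\le C|\theta|W .
\end{gathered}
\end{equation}
For real $\tau$ consider the bilinear form on $H^1_0(B)$
$$
\mathfrak b_{\tau,\theta}(u,v)=\int_B\Big\{\Gamma_\theta(\nabla u-i\tau\widetilde A_\theta u)\cdot(\nabla v+i\tau\widetilde A_\theta v)+\tau^2\widetilde W_\theta uv\Big\}J_\theta\,dx .
$$
The diamagnetic and Poincar\'e inequalities give $\mathfrak b_{\tau,0}(u,\bar u)\ge c\|u\|_{L^2}^2$. By \eqref{eq:schwarz}, $\mathfrak b_{\tau,\theta}(u,\bar u)=(1+O(\theta))\mathfrak b_{\tau,0}(u,\bar u)$. Both statements are uniform in $\tau$. Hence, for $\theta$ in a fixed disc, the equation $\mathfrak b_{\tau,\theta}(\mathcal R_{\tau,\theta}\varphi,v)=\int\varphi v$, $v\in H^1_0(B)$, defines uniformly bounded operators $\mathcal R_{\tau,\theta}$ on $L^2(B)$, holomorphic in $\theta$. The operator $\mathcal R_\tau=\mathcal R_{\tau,0}$ is the inverse of $L_\tau$ with Dirichlet conditions.

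For real $\theta$ and $\tau'=\tau e^{-\kappa\theta}$, a change of variables shows that
$$
\mathfrak b_{\tau',0}(u,v)=\mathfrak b_{\tau,\theta}\big(e^{-i\tau G_\theta}u\circ F_\theta,\ e^{i\tau G_\theta}v\circ F_\theta\big).
$$
It follows that
\begin{equation}\label{eq:cont}
\int_B(\mathcal R_{\tau'}\varphi)\,\psi=\int_B\mathcal R_{\tau,\theta}\big(J_\theta e^{-i\tau G_\theta}\varphi\circ F_\theta\big)\,J_\theta e^{i\tau G_\theta}\psi\circ F_\theta .
\end{equation}
When $\varphi$ and $\psi$ are entire, the right hand side is holomorphic in $\theta$.

Let $\mathcal E$ be the bounded operator on $L^2(B\times\R)$ which acts as $\mathcal R_\tau$ after Fourier transformation in $t$. On $C_0^\infty(B\times\R)$ we have $P\mathcal E=\mathcal EP=I$. The kernel of $\mathcal E$ is $\mathcal K(x,y,t-t')$. Extending $\mathcal R_\tau$ by zero to $L^2(\R^n)$, we regard $\mathcal K$ as a tempered distribution in $\R^{2n+1}$. We claim that $\mathcal K$ is analytic in
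$$
\mathcal O=(B\times B\times\R)\setminus\{x=y,\ t=0\}.
$$
In $\mathcal O$ it is annihilated by $P(x,D_x,D_t)$ and by $P(y,-D_y,D_t)$. The analytic wave front set of a null solution of an operator with analytic coefficients lies in the characteristic set (\cite{H1}, Theorem 8.6.1). So we only have to exclude from $WF_a(\mathcal K)$ the points $(0,0,t_0;0,0,\pm1)$ with $t_0\ne0$.

We use the FBI characterization of $WF_a$, \cite{Sj82}: a point is outside $WF_a(\mathcal K)$ if the value of $\mathcal K$ on the test function $X'\mapsto e^{-i\lambda X'\cdot\Xi-\lambda|X'-X|^2/2}$ is $O(e^{-c\lambda})$ as $\lambda\to+\infty$, uniformly for $(X,\Xi)$ near that point. Let $X=(x,y,t)$ and $\Xi=(\xi,\eta,\sigma)$ be within distance $\delta$ of $(0,0,t_0)$ and $(0,0,\pm1)$. The value in question has the same modulus as
\begin{equation}\label{eq:fbi}
\frac1{\sqrt{2\pi\lambda}}\int_\R e^{it\tau-(\tau-\lambda\sigma)^2/(2\lambda)}\,\mathfrak m(\tau)\,d\tau,\qquad\mathfrak m(\tau)=\int_B(\mathcal R_\tau\varphi)\psi .
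\end{equation}
Here $\psi(w)=e^{-i\lambda w\cdot\xi-\lambda(w-x)\cdot(w-x)/2}$, and $\varphi$ is defined in the same way from $(y,\eta)$.

The function $\mathfrak m$ is bounded on $\R$, uniformly in $X$, $\Xi$, $\lambda$. By \eqref{eq:schwarz} we have $\frac12\re(F_\theta\cdot F_\theta)\ge|G_\theta|$ for small $\theta$. Hence \eqref{eq:cont}, used with $\tau=\pm\lambda$, extends $\mathfrak m$ holomorphically to the disc of center $\pm\lambda$ and radius $2c_0\lambda$, where
$$
|\mathfrak m|\le Ce^{C\delta\lambda}.
$$
The constants $c_0$ and $C$ do not depend on $\delta$ or $\lambda$.

Let $c_1=\frac12\min(c_0,|t_0|)$. In \eqref{eq:fbi} replace the segment $|\tau\mp\lambda|\le c_0\lambda$ by the other three sides of the rectangle of height $c_1\lambda$ built on it in the half plane $t_0\im\tau\ge0$. On the horizontal side and on the vertical sides the integrand is bounded, respectively, by
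$$
Ce^{-\lambda(|t_0|c_1-c_1^2/2-C\delta)}\qquad\text{and}\qquad Ce^{-\lambda((c_0^2-c_1^2)/2-C\delta)} .
$$
On the rest of the real line the Gaussian factor gives an exponentially small contribution. For small $\delta$, \eqref{eq:fbi} is thus $O(e^{-c\lambda})$, and the claim follows.

Finally let $Pu$ be analytic near a point of the line $x=0$; elsewhere $P$ is elliptic. The hyperplane $x_1=0$ is not characteristic. By the Cauchy--Kovalevskaya theorem we may therefore subtract an analytic function from $u$ and assume that $Pu=0$ near the point. Then $u$ is smooth there, by (H). If $\vartheta$ is a cutoff function with small support, equal to $1$ near the point, then $\vartheta u=\mathcal E([P,\vartheta]u)$. Since $[P,\vartheta]u$ vanishes near the point, the claim shows that $u$ is analytic there.
\end{proof}

We apply the proposition to \eqref{eq:def}, with $\kappa=a+1$ and $B$ the unit ball. The dilation $\delta_\theta$ alone need not satisfy \eqref{eq:S}, because it acts differently on the two terms of $Y_j\cdot p-\zeta(\mu)f_j$. The function $\chi$ allows us to correct this by a shift of $p$. Put
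$$
\varsigma=e^{3\theta}\zeta(\mu_\theta)-\zeta(\mu),
$$
$$
F_\theta(x)=\delta_\theta\big(z,\ x',\ x''+\rho^2\varsigma\,(\nabla\chi)(q)\big),\qquad G_\theta(x)=\rho^{a+4}\varsigma\,\chi(q).
$$
The terms containing $\chi$ are defined to be $0$ at $z=0$.

From \eqref{eq:slow} and the inequality $|\nabla_z\mu|\le C\jp\mu/\rho$ we obtain $|\varsigma|\le C$ and $|\nabla_z\varsigma|\le C/\rho$. Moreover $|\nabla_zq|\le C|q|\rho^{-1/2}$. By \eqref{eq:chi}, $F_\theta$ and $G_\theta$ are therefore continuous, with uniformly bounded derivatives for $z\ne0$, and
\begin{equation}\label{eq:Gz}
|\nabla_zG_\theta|\le C\rho^{a+3}.
\end{equation}
So they are uniformly Lipschitz. Being holomorphic in $\theta$ at each $x$, they are holomorphic with values in the Lipschitz maps. The conditions at $x=0$, at $\theta=0$ and for real $\theta$ are clear.

Since $\delta_\theta^*A=e^{\kappa\theta}A$, we have
$$
e^{-\kappa\theta}F_\theta^*A-A=\rho^{a+2}\varsigma\,(\nabla\chi)(q)\cdot dx'=dG_\theta-\nabla_zG_\theta\cdot dz .
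$$
As $W^{1/2}\ge\rho^{a+2}\epsilon\ge\rho^{a+3}$, the second inequality in \eqref{eq:S} follows from \eqref{eq:Gz}.

Composition with $F_\theta$ acts on $\rho,q,\mu,\epsilon$ as $\delta_\theta$ does, and it replaces $p$ by $e^{-3\theta}(p+\varsigma\nabla\chi)$. By the choice of $\varsigma$ it turns $Y_j\cdot p-\zeta(\mu)f_j$ into
$$
e^{-3\theta}\big\{Y_j\cdot p-\zeta(\mu)f_j+\varsigma\,(Y_j\chi-f_j)\big\},
$$
where the last term is $O(|g|)$. It turns $\epsilon p$ into a quantity which is $O(\epsilon|p|+\epsilon)$. Together with \eqref{eq:slow} and $|F_\theta(x)|\le C|x|$, this gives $|W\circ F_\theta|\le CW$. Proposition \ref{prop:ah} applies, and Theorem \ref{th:3} is proved.

\section{Proof of Theorems \ref{th:1} and \ref{th:2}}

We only have to choose the data in Theorem \ref{th:3}. For a variable $v_l\in\C=\R^2$ we denote by $\Omega_l$ the real vector field generating its rotations, so that $\Omega_lv_l=iv_l$.

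\begin{proof}[Proof of Theorem \ref{th:1}]
Let $\ell=\max(1,\deg Q)$ and $N=5\ell+2$. We take $d=3m+3$ and
$$
q=(w,v,\lambda)\in\R^3\times\C^m\times\R^m,\qquad w=(w_0,w_1,w_2).
$$
Write $\partial_j=\partial/\partial w_j$ and $\mathbf 1=(1,\dots,1)\in\C^m$. The data are
\begin{align*}
Y_1&=(1+w_0^2)(w_1\partial_0-w_0\partial_1)+4w_1\sum_l\lambda_l\Omega_l,& f_1&=0,\\
Y_2&=\jp\lambda^{2N}(w_2\partial_0-w_0\partial_2),& f_2&=w_2,
\end{align*}
and $g=\jp q^{2N}g^0$, where
$$
g^0=\big(|w|^2-1,\ |v|^2-m,\ w_1w_2,\ w_2(v-\mathbf1),\ Q(\lambda)\big).
$$
They have integer coefficients, and the resulting operator $P_Q$ in $\R^{6m+13}$ is computable from $Q$. Both fields annihilate $\lambda$, $|w|^2$ and $|v|^2$. The field $Y_1$ also annihilates the functions
$$
I_l=v_l\,e^{-4i\lambda_l\arctan w_0}.
$$

\noindent
\textbf{Case of an integer zero.}
Let $Q(\lambda)=0$ with $\lambda\in\Z^m$. Start from $w=(-1,0,0)$, $v=\mathbf1$. Follow $Y_2$ along a half circle in the plane $w_1=0$, up to $w=(1,0,0)$. Along this arc $v=\mathbf1$, and the time integral of $f_2$ is $2\jp\lambda^{-2N}$. Then follow $Y_1$ along a half circle in the plane $w_2=0$, back to $w=(-1,0,0)$. Since $I_l$ is constant on this arc, the final value of $v_l$ is $e^{-2\pi i\lambda_l}=1$. The curve is closed, lies in $g^{-1}(0)$, and satisfies \eqref{eq:loop}. Theorem \ref{th:3} i) applies.

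\medskip\noindent
\textbf{Case of no integer zero.}
Put
$$
S=\sum_l\sin^2\pi\lambda_l,\qquad\Delta=S+Q^2 .
$$
If $\lambda'\in\Z^m$ is a lattice point nearest to $\lambda$, then $|\lambda-\lambda'|\le S^{1/2}$ and
$$
1\le|Q(\lambda')|\le|Q(\lambda)|+C\jp\lambda^\ell S^{1/2}.
$$
Hence $\Delta\ge c\jp\lambda^{-2\ell}$, and the derivatives of $1/\Delta$ of order at most two are $O(\jp\lambda^{10\ell})$. Define
$$
\chi_1(w_0,v,\lambda)=-\sum_l\sin(\pi\lambda_l)\im I_l,\qquad
\chi_2(w_0,\lambda)=\frac{Sw_0-\chi_1(w_0,\mathbf1,\lambda)}{1-w_0^2}.
$$
Since $\chi_1(\pm1,\mathbf1,\lambda)=\pm S$, the function $\chi_2$ is smooth. Let $\vartheta$ be a smooth, compactly supported function of $|w|^2+|v|^2$, equal to $1$ near the value $m+1$, and set
$$
\chi_0=\chi_1+w_2^2\chi_2,\qquad\chi=\vartheta\,\jp\lambda^{-2N}\Delta^{-1}\chi_0 .
$$
On $\supp\vartheta$ the derivatives of order $j$ of $\chi_1$ and $\chi_2$ are $O(\jp\lambda^{j+1})$, and $\jp q\le C\jp\lambda$. Thus $\chi$ and its derivatives of order at most two are $O(\jp q^{10\ell+3-2N})=O(\jp q^{-1})$. This gives the second condition in \eqref{eq:chi}.

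To check the first one, note that $Y_1\chi_0=(1+w_0^2)w_1w_2^2\,\partial_0\chi_2$, so that $Y_1\chi=O(|g|)$. Next, differentiating the identity which defines $\chi_2$, we find
\begin{multline*}
(w_2\partial_0-w_0\partial_2)\chi_0=Sw_2+w_2\big(\partial_0\chi_1(w_0,v,\lambda)-\partial_0\chi_1(w_0,\mathbf1,\lambda)\big)\\
+w_2\big(|w|^2-1-w_1^2\big)\partial_0\chi_2 .
\end{multline*}
On $\supp\vartheta$ the last two terms are $O(\jp\lambda^2|g^0|)$. Therefore
$$
Y_2\chi-f_2=(\vartheta-1)w_2-\vartheta w_2\,\frac{Q^2}{\Delta}+O\big(\jp\lambda^{2\ell+2}|g^0|\big).
$$
We have $|g^0|\ge c$ where $\vartheta\ne1$, and $Q^2/\Delta\le C\jp\lambda^\ell|Q|$. So $Y_2\chi-f_2=O(|g|)$, and Theorem \ref{th:3} ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:2}]
Let $d=4$, $q=(v_1,v_2)\in\C^2$ and $\Pi=|2-v_1|^2|2-v_2|^2$. We take the single field $Y=\Pi\,(\Omega_1+\lambda\Omega_2)$, together with
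$$
f=9-\Pi,\qquad g=\jp q^4\big(|v_1|^2-1,\ |v_2|^2-1\big).
$$
The integers $K$ and $a$ can be chosen independently of $\lambda$. The set $g^{-1}(0)$ is the torus $v_l=e^{i\alpha_l}$. On it the expansion of the Poisson kernel gives
$$
\frac f\Pi=\sum_{k\in\Z^2\setminus\{0\}}2^{-|k_1|-|k_2|}e^{ik\cdot\alpha}.
$$

If $\lambda$ is rational, the orbit of $\Omega_1+\lambda\Omega_2$ through $\alpha=0$ is closed. The mean of $f/\Pi$ along it is the sum of the coefficients with $k_1+\lambda k_2=0$, which is positive. So \eqref{eq:loop} holds.

If $\lambda$ is irrational and not a Liouville number, $|k_1+\lambda k_2|^{-1}$ grows at most polynomially in $k$. Termwise division then gives a real smooth solution of $(\Omega_1+\lambda\Omega_2)\chi=f/\Pi$ on the torus. Extend it to a function in $C_0^\infty(\C^2)$. Then $Y\chi-f$ vanishes on the torus, where $dg$ has rank two, and is $O(\jp q^4)$ at infinity. So \eqref{eq:chi} holds.
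\end{proof}

\setcounter{section}{0}
\renewcommand\thesection{\Alph{section}}
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:decay}]
Let $B_\varrho$ denote the ball of radius $\varrho$ centered at $0$. We first show that a solution $u\in L^2(B_\varrho)$ of $L_{\tau,\theta}u=0$, or of $L_{\tau'}u=0$ with $\tau'=\tau e^{-\kappa\theta}$, extends holomorphically, with
\begin{equation}\label{eq:ext}
|u(x+iy)|\le C\tau^{n/2}e^{C\tau|y|}\|u\|_{L^2(B_\varrho)},\qquad|x|\le\varrho/2,\quad|y|\le c .
\end{equation}
The constants depend on $\varrho$, and are uniform for $\tau\ge1$ and small $\theta$.

Either equation has the form $\mathcal P_\theta(e^{i\tau t}u)=0$, where $\mathcal P_\theta(x,D_x,D_t)$ has polynomial coefficients of bounded degree, differing from those of $P$ by $O(\theta)$. The operators $\mathcal P_\theta+D_t^2+D_{t'}^2$ are uniformly elliptic over $B_\varrho$ for small $\theta$, and they annihilate $e^{i\tau t+\tau t'}u(x)$. Solutions of an elliptic equation with analytic coefficients extend to a complex neighborhood of any compact subset, with a bound by their $L^2$ norm. The neighborhood and the constant depend only on the domains, the ellipticity constant and the analytic bounds of the coefficients, \cite{MN}. Hence $|u|\le Ce^{C\tau}\|u\|_{L^2(B_\varrho)}$ in a fixed complex neighborhood of $\overline B_{3\varrho/4}$. At the real points of that ball, interior estimates on balls of radius comparable to $1/\tau$ give $|u|\le C\tau^{n/2}\|u\|_{L^2(B_\varrho)}$. Applying \eqref{eq:two} to $\nu\mapsto u(x+\nu y/|y|)$ we obtain \eqref{eq:ext}.

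Now choose $\varrho$ so that $B_{4\varrho}\subset B$ and $P$ is analytic hypoelliptic in $B_\varrho\times(-\varrho,\varrho)$. The bounded solutions of $P\mathcal U=0$ in this set form a Banach space. It is the union, over $l\ge1$, of the sets defined by
$$
|\partial_t^j\mathcal U(x,0)|\le l^{j+1}j!\qquad(|x|\le\varrho/2,\ j\ge0).
$$
These sets are convex and symmetric, and they are closed because $P$ is hypoelliptic. By Baire's theorem one of them contains a ball about $0$, that is,
$$
\sup_{|x|\le\varrho/2}|\partial_t^j\mathcal U(x,0)|\le C^{j+1}j!\,\sup|\mathcal U| .
$$
Take $\mathcal U=e^{i\tau't}v(x)$, where $v$ is bounded and $L_{\tau'}v=0$, and let $j$ be the integer part of a small fixed multiple of $\tau$. We get
\begin{equation}\label{eq:baire}
\sup_{B_{\varrho/2}}|v|\le Ce^{-c\tau+C|\theta|\tau}\sup_{B_\varrho}|v| .
\end{equation}

Finally let $L_{\tau,\theta}u=0$ in $B$. By \eqref{eq:ext} and \eqref{eq:conj}, the function $v=u\circ\delta_\theta^{-1}$ is defined in $B_\varrho$ and solves $L_{\tau'}v=0$, with
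$$
\sup_{B_\varrho}|v|\le C\tau^{n/2}e^{C|\theta|\tau}\|u\|_{L^2(B)} .
$$
Applying \eqref{eq:ext} to $v$ in $B_{\varrho/2}$, and using $u=v\circ\delta_\theta$, we also have
$$
\sup_{B_{\varrho/8}}|u|\le C\tau^{n/2}e^{C|\theta|\tau}\sup_{B_{\varrho/2}}|v| .
$$
These two inequalities and \eqref{eq:baire} prove the lemma, with $B'=B_{\varrho/8}$ and $\theta_1$ small.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:garding}]
We take $B$ inside the unit ball, so that $\rho\le1$ and $\rho\le\epsilon\le2$. Constants denoted by $C$ may depend on the parameters \eqref{eq:par}, but not on $k$. Definition \eqref{eq:Lambda}, and summation over $j$, give
\begin{equation}\label{eq:id}
R^ar_j^2=r_{*j}^2+\rho_*^2r_j\Lambda_j,\qquad R^{a+1}=1+\rho_*\,r\cdot\Lambda .
\end{equation}

a) Let $|f|^2=\sum f_j^2$ and $\mathcal B=R^{a+2}(\mu+2)|f(q)|$. We have $|\mu_\theta|\le2(\mu+2)$ for small $\theta$. Expanding the squares in \eqref{eq:calW} and using \eqref{eq:slow}, we obtain
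$$
\big|e^{-\theta}|\Lambda|^2+\rho_*^{-2a-4}W_\theta-V_k\big|\le\big(\tfrac18+C_0|\theta|\big)V_k+C_0\mathcal B^2 ,
$$
where $C_0$ depends only on $P$. The terms of $\mathfrak l_{k,\theta}$ and $\mathfrak n_k$ which contain derivatives differ by factors $1+O(\theta)$. It is thus enough to prove, for a given $\delta>0$, that
\begin{equation}\label{eq:goal}
\mathcal B\le\delta V_k^{1/2}+C
\end{equation}
in a ball $B$ depending only on $P$ and $\delta$.

Since $\mu+2\le3(1+\mu^2)$, inequality \eqref{eq:goal} holds at the points where $3|f|\le\delta\epsilon\jp q^{2K}$. The choice of $K$ gives $|f|^5=O(\jp q^{2K})$. At the remaining points we therefore have
\begin{equation}\label{eq:f}
|f(q)|\le C_1\epsilon^{-1/4},
\end{equation}
where $C_1$ depends only on $P$ and $\delta$.

Multiply the second identity in \eqref{eq:id} by $R$ and use $R\le2+\frac12R^{a+2}$. This gives $R^{a+2}\le4+2\rho^{3/2}|\Lambda|$. The first identity, with $j=2$, gives
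$$
R^{a+2}(\mu+1)=\rho_*^{-2}R^ar_2^2\le C+\rho^{1/2}|\Lambda| .
$$
Hence $R^{a+2}(\mu+2)\le C+3\rho^{1/2}|\Lambda|$. From \eqref{eq:f} and $\epsilon\ge\rho$ it follows that
\begin{equation}\label{eq:B}
\mathcal B\le C\epsilon^{-1/4}+3C_1\rho^{1/4}|\Lambda| .
\end{equation}
We choose $B$ so small that $3C_1\rho^{1/4}\le\delta/2$ in $B$. To estimate the other term in \eqref{eq:B} we use \eqref{eq:id} with $j=3$:
$$
\frac{r_{*3}^2}{\rho_*}=R^{a+1}\frac{r_3^2}\rho-\rho_*r_3\Lambda_3\le(1+|\Lambda|)\,\epsilon+\epsilon^{1/2}|\Lambda| .
$$
The left hand side tends to $\epsilon_0>0$. So $\epsilon^{-1/4}\le C(1+|\Lambda|)^{1/2}$ for large $k$, and the first term in \eqref{eq:B} is at most $\delta|\Lambda|/2+C$. This proves \eqref{eq:goal}.

b) Let $V_k\le T$, so that $\Lambda$ is bounded. The second identity in \eqref{eq:id} shows first that $R=1+O(\rho_*)$, and then, since $|r|=\rho^{1/2}$, that $R=1+O(\rho_*^{3/2})$. The first identity gives
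$$
|R^{a/2}r_j-r_{*j}|=\frac{\rho_*^2\,r_j|\Lambda_j|}{R^{a/2}r_j+r_{*j}}=O(\rho_*^2).
$$
Thus $r-r_*=O(\rho_*^2)$, which means that $y$ is bounded. In particular $\epsilon\ge\epsilon_0/2$ for large $k$. The inequality
$$
R^{2a+4}\epsilon^2\big(|p|^2+\jp q^{4K}\big)\le V_k\le T
$$
then bounds $\tilde q=R^2q$ and $\tilde p=R^2p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} J. Aguilar and J. M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. \textbf{22} (1971), 269--279.

\bibitem{ABM} P. Albano, A. Bove and M. Mughetti, \emph{Analytic hypoellipticity for sums of squares and the Treves conjecture}, arXiv preprint, May 2016; J. Funct. Anal. \textbf{274} (2018), 2725--2753.

\bibitem{BG} M. S. Baouendi and C. Goulaouic, \emph{Nonanalytic-hypoellipticity for some degenerate elliptic operators}, Bull. Amer. Math. Soc. \textbf{78} (1972), 483--486.

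\bibitem{BM2} A. Bove and M. Mughetti, \emph{Analytic hypoellipticity for sums of squares and the Treves conjecture, II}, Anal. PDE \textbf{10} (2017), 1613--1635.

\bibitem{BMs} A. Bove and M. Mughetti, \emph{Analytic regularity for solutions to sums of squares: an assessment}, Complex Anal. Synerg. \textbf{6} (2020).

\bibitem{BM26} A. Bove and M. Mughetti, \emph{Gevrey regularity for a sum of two squares in two variables}, arXiv:2610.35427.

\bibitem{BT} A. Bove and F. Treves, \emph{On the Gevrey hypo-ellipticity of sums of squares of vector fields}, Ann. Inst. Fourier \textbf{54} (2004), 1443--1475.

\bibitem{C96} M. Christ, \emph{Analytic hypoellipticity in dimension two}, arXiv:math/9602209.

\bibitem{C98} M. Christ, \emph{Hypoellipticity: geometrization and speculation}, arXiv:math/9801142.

\bibitem{CH} P. D. Cordaro and N. Hanges, \emph{A new proof of Okaji's theorem for a class of sum of squares operators}, Ann. Inst. Fourier \textbf{59} (2009), 595--619.

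\bibitem{DL} J. Denef and L. Lipshitz, \emph{Power series solutions of algebraic differential equations}, Math. Ann. \textbf{267} (1984), 213--238.

\bibitem{GW} S. J. Greenfield and N. R. Wallach, \emph{Global hypoellipticity and Liouville numbers}, Proc. Amer. Math. Soc. \textbf{31} (1972), 112--114.

\bibitem{Gr} V. V. Gru\v sin, \emph{On a class of elliptic pseudodifferential operators degenerate on a submanifold}, Math. USSR Sb. \textbf{13} (1971), 155--185.

\bibitem{HN} N. Hatano and D. R. Nelson, \emph{Localization transitions in non-Hermitian quantum mechanics}, Phys. Rev. Lett. \textbf{77} (1996), 570--573.

\bibitem{H67} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967), 147--171.

\bibitem{H1} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Ma} Yu. V. Matiyasevich, \emph{Hilbert's Tenth Problem}, MIT Press, 1993.

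\bibitem{MN} C. B. Morrey and L. Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{10} (1957), 271--290.

\bibitem{OR} O. A. Ole\u\i nik and E. V. Radkevi\v c, \emph{On the analyticity of solutions of linear partial differential equations}, Mat. Sb. \textbf{90} (1973), 592--606.

\bibitem{Ri} D. Richardson, \emph{Some undecidable problems involving elementary functions of a real variable}, J. Symbolic Logic \textbf{33} (1968), 514--520.

\bibitem{Sch} H. H. Schaefer, \emph{Banach Lattices and Positive Operators}, Springer, 1974.

\bibitem{Sj82} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque \textbf{95} (1982).

\bibitem{Sj83} J. Sj\"ostrand, \emph{Analytic wavefront sets and operators with multiple characteristics}, Hokkaido Math. J. \textbf{12} (1983), 392--433.

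\bibitem{Sun} Z.-W. Sun, \emph{Further results on Hilbert's Tenth Problem}, Sci. China Math. \textbf{64} (2021), 281--306.

\bibitem{Ta} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem}, Acta Math. \textbf{145} (1980), 177--204.

\bibitem{T78} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem}, Comm. Partial Differential Equations \textbf{3} (1978), 475--642.

\bibitem{T99} F. Treves, \emph{Symplectic geometry and analytic hypo-ellipticity}, in Differential Equations: La Pietra 1996, Proc. Sympos. Pure Math. \textbf{65}, Amer. Math. Soc., 1999, 201--219.

\end{thebibliography}

\end{document}
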